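\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\vt}{\vartheta}
\newcommand{\bx}{\mathbf x}

\begin{document}

\title{First-Order Mean-Field Games with Empty Regions:\\ Optimal Regularity in the Plane and Its Failure in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
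\maketitle

\begin{abstract}
Equilibria of first-order mean-field games may leave part of the domain empty. We determine their optimal interior regularity in the plane. For every smooth coercive Hamiltonian with positive definite Hessian in the momentum, and every increasing coupling $g$ of power type at $m=0$, the pressure $P=g(m)-g(0)$ is H\"older continuous with exponent $2/3$; in fact, $P^{3/2}$ is Lipschitz. Nothing is assumed about the empty set or the sign of the potential. Where agents move at positive speed, their velocity is of class $C^{1/3}$ up to the free boundary, and every free boundary point is an endpoint of a $C^{1,1/2}$ trajectory contained in the free boundary. For every coupling, an explicit solution with a cusp-shaped empty region attains all three exponents. The results also cover time-dependent games in one space dimension.

The plane is exceptional. By constructing solutions in which an empty ball collapses to a point, we show that the exponent $2/3$ fails in every higher dimension, and that any H\"older exponent valid for all solutions must decay exponentially with the dimension.
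\end{abstract}

\section{Introduction}

Alharbi, Ashrafyan, and Gomes \cite{AAG} introduced a stationary mean-field game (MFG) for a crowd that enters a bounded domain through one part of the boundary and leaves through another. They proved that weak solutions exist and that the density, a priori only an element of a Lebesgue space, is unique. Their examples show that the crowd can avoid whole regions. The system loses ellipticity there, so elliptic theory does not tell us how an equilibrium behaves at the edge of the crowd. We study this question for the interior equations of their model.

\begin{problem}[\bfseries Regularity across empty regions]\label{pb}
Let $\Omega\subset\R^d$ be open, and let $m\ge0$ and $u$ satisfy
\begin{equation}\label{MFG}
\begin{cases}
H(x,Du)\le g(m),\ \text{with equality where } m>0, &\text{in }\Omega,\\
-\Div\big(mD_pH(x,Du)\big)=0 &\text{in }\Omega.
\end{cases}
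\end{equation}
Find the optimal regularity of the \emph{pressure} $P=g(m)-g(0)$, and describe the boundary of the \emph{occupied set} $O=\{m>0\}$.
\end{problem}

\subsection{Background and prior work}

Existence for the entry-exit model was revisited in \cite{AG}. H\"older continuity of the value function in stationary first-order games is proved in \cite{ADGU}, and Sobolev estimates for the density in first-order games appear in \cite{GM}.

Sharp results at a free boundary are known for the time-dependent system
\begin{equation}\label{TD}
-u_t+\tfrac12|Du|^2=m^\beta,\qquad m_t-\Div(mDu)=0,\qquad x\in\R^N,
\end{equation}
when $N=1$. If the initial density is supported on one interval and satisfies nondegeneracy and concavity conditions at its ends, Cardaliaguet, Munoz, and Porretta \cite{CMP} obtained a H\"older continuous pressure, and Munoz \cite{Mu} improved this to a Lipschitz pressure and a smooth free boundary. Those hypotheses prevent the crowd from splitting or merging. We will see that these events determine the optimal exponent in general.

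System \eqref{MFG} also contains the congested transport equation $\Div\big((|Du|-1)_+^{q-1}Du/|Du|\big)=0$, $q\ge2$, of \cite{BCS}. Continuity of $(|Du|-1)_+$ is due to Santambrogio and Vespri \cite{SV} in the plane and to Colombo and Figalli \cite{CF} in all dimensions; see also \cite{BDGP}. Finding the best modulus of continuity is listed as an open question in \cite[Remark 3.8]{St}. In our setting, the set of degenerate gradients $\{p:H(x,p)\le g(0)\}$ also moves with $x$, and it may shrink to a point and disappear.

\subsection{Main results}

The assumptions and the notion of solution are given in Section~\ref{sec:ass}. They include the weak solutions of \cite{AAG} for $H=\frac12|p|^2+V(x)$ and $g(m)=m^\beta$, with any smooth $V$ and any $\beta>0$.

\begin{theorem}\label{thm:main}
Let $d=2$, let Assumptions~\ref{aH} and~\ref{ag} hold, and let $(m,u)$ be a weak solution of \eqref{MFG}. Then $P$ is continuous, $u$ is smooth in $O$, and for every compact $K\subset\Omega$,
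\begin{equation}\label{main}
P^{1/2}|DP|+P|D^2u|+|D_pH(x,Du)\cdot DP|\le C\qquad\text{in }O\cap K.
\end{equation}
The constant depends on the solution only through a local Lipschitz bound for $u$. In particular, $P^{3/2}$ is locally Lipschitz in $\Omega$ and $P\in C^{2/3}_{\rm loc}(\Omega)$.
\end{theorem}

The exponent depends neither on the Hamiltonian nor on the coupling. The next result shows that, where agents move, the free boundary has no isolated points and is made of trajectories.

\begin{theorem}\label{thm:fb}
In the setting of Theorem~\ref{thm:main}, let $x_0\in\Omega\cap\partial O$ satisfy $\min_pH(x_0,p)<g(0)$. Near $x_0$, the field $Du|_O$ has a $C^{1/3}$ extension to $\overline O$. There is a regular $C^{1,1/2}$ curve in $\overline O$ that passes through $x_0$ and is everywhere tangent to $D_pH(x,Du)$, and at least one of the two halves into which $x_0$ divides it lies in $\partial O$.
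\end{theorem}

\begin{theorem}\label{thm:sharp}
\begin{enumerate}
\item[(a)] Let $d=2$. For every $g$ satisfying Assumption~\ref{ag} and $H=\frac12(|p|^2-1)+g(0)$, there is a weak solution for which none of the exponents $2/3$, $1/3$, $1/2$ above can be increased.
\item[(b)] Let $\beta>0$ and $N\ge2$. There are $\alpha\in(0,2/3)$ and a weak solution of \eqref{TD} in $\R\times\R^N$ whose pressure at $t=0$ is a positive multiple of $|x|^\alpha$ along a line through the origin. If $N$ is large, depending on $\beta$, one can take
\[
\alpha\le2\exp\Big(-\frac{\beta N}{10(\beta+2)}\Big).
\]
The same loss of regularity occurs for \eqref{MFG} in dimension $d=N+1$, for suitable data satisfying Assumptions~\ref{aH} and~\ref{ag}.
\end{enumerate}
\end{theorem}

All our estimates are interior, and we do not determine the optimal exponent for $d\ge3$. The exponent $1/3$ is also optimal for gradients of planar infinity-harmonic functions \cite{Xu}; that result is not used here.

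Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:ex}. In Section~\ref{sec:stream}, we use the value function and the stream function as coordinates. Mass coordinates are classical in gas dynamics, and Lagrangian coordinates are central to \cite{CMP,Mu}; here they must be constructed with no information on the empty set. Section~\ref{sec:growth} contains the main argument, which is modeled on Beurling's estimate for harmonic measure: a point of low density is attached to a long, thin continuum of low density, and this continuum forces the solution below a cusp-shaped barrier. Section~\ref{sec:proofs} treats the points where agents come to rest and completes the proofs. Appendix~\ref{app} proves a preliminary continuity result.

\section{Assumptions, Weak Solutions, and Preliminary Results}\label{sec:ass}

\subsection{Notation}

Subtracting a constant from $H$ and $g$, we assume that $g(0)=0$, and we set
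\[
V(x)=\min_pH(x,p).
\]
In the plane, $\xi^\perp$ is the rotation of $\xi$ by $\pi/2$, and $e=e(\vt)=(\cos\vt,\sin\vt)$. We write $A\asymp B$ if $A/C\le B\le CA$. A \emph{continuum} is a compact connected set.

\subsection{Assumptions}

\begin{assumption}\label{aH}
$H\in C^\infty(\Omega\times\R^d)$, the matrix $D_p^2H$ is positive definite, and $H(x,p)\to\infty$ as $|p|\to\infty$.
\end{assumption}

\begin{assumption}\label{ag}
The coupling $g$ is a bijection of $[0,\infty)$ with $g^{-1}(z)=z^{1/\beta}\gamma(z)$, where $\beta>0$ and $\gamma\in C^\infty([0,\infty))$ is positive. Moreover, $(g^{-1})'>0$ on $(0,\infty)$.
\end{assumption}

Examples are $g(m)=m^\beta$ and, with $\beta=1$, every unbounded $g\in C^\infty([0,\infty))$ with $g'>0$. Two auxiliary exponents appear throughout:
\[
a=1+\frac2\beta,\qquad n=a+1 .
\]

\subsection{Weak solutions}

\begin{definition}
A \emph{weak solution} of \eqref{MFG} is a pair $(m,u)$ such that $u$ is locally Lipschitz, $g(m)=H(x,Du)_+$ almost everywhere, and $\Div(mD_pH(x,Du))=0$ in distributions. Weak solutions of time-dependent systems are defined in the same way, in space-time.
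\end{definition}

\begin{remark}
Lipschitz continuity is automatic in the standard models. Let $G'=g^{-1}$ on $[0,\infty)$ and $G=0$ on $(-\infty,0]$. The Sobolev solutions of \cite{AAG} are local minimizers of $\int F(x,Du)$ with $F=G(H)$. By \cite{FFM}, local minimizers are locally Lipschitz if, for some $q>1$ and all large $|p|$,
\[
F\asymp|p|^q,\qquad D_p^2F\ge|p|^{q-2}I/C,\qquad |D^2_{xp}F|\le C|p|^{q-1}.
\]
This holds for $g(m)=m^\beta$ with $H=\frac12|p|^2+V(x)$ or $H=(1+|p|^2)^{s/2}-1+V(x)$, $s>1$.
\end{remark}

\begin{remark}\label{rem:time}
Consider a time-dependent game with a smooth Hamiltonian $\mathcal H(t,x,p)$, where $D_p^2\mathcal H>0$. In space-time it has the form \eqref{MFG} with $H_0=-p_0+\mathcal H(t,x,p)$. Given a Lipschitz solution on a bounded set, put
\[
H=\frac{e^{\delta H_0}-1}{\delta}+\psi(p_0,p),\qquad \tilde m=me^{-\delta P},\qquad \tilde P=\frac{e^{\delta P}-1}{\delta},
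\]
where $\psi$ is smooth, convex, coercive, and zero on a large ball. Then $H$ satisfies Assumption~\ref{aH}, and the flux is unchanged. For small $\delta>0$, the relation between $\tilde m$ and $\tilde P$ on the range of the solution extends to a coupling satisfying Assumption~\ref{ag}. Hence Theorems~\ref{thm:main} and~\ref{thm:fb} apply to time-dependent games in one space dimension, and the last assertion of Theorem~\ref{thm:sharp}(b) follows from the first two.
\end{remark}

\subsection{Continuity}

From Section~\ref{sec:stream} on, $d=2$ and all constants are \emph{uniform}. This means that they depend only on $\beta$, a bound for $|Du|$, the distance to $\partial\Omega$, and a given set of pairs $(H,\gamma)$ that satisfy the assumptions and form a compact subset of $C^\infty_{\rm loc}$. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:cont}
Let $d=2$. Then $P$ has a uniform local modulus of continuity, and $u$ is smooth in $O$. For each $\delta>0$, all derivatives of $u$ have uniform local bounds on $\{P\ge\delta\}$.
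\end{lemma}

\section{Examples}\label{sec:ex}

\subsection{A stream that splits at a cusp}

We use Chaplygin's hodograph method. The solution is a relative of Ringleb's flow, and the same method gives explicit viscoplastic flows \cite{Cr}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(a)]
For $q>1$, let
\[
m(q)=g^{-1}\Big(\frac{q^2-1}2\Big),\qquad \Pi(q)=\int_1^qm(s)s\,ds,\qquad k(q)=\frac{\Pi}{mq^2}.
\]
Then $0<k<1/2$, and $k$ is smooth up to $q=1$ with $k(1)=0$ and $k'(1)=k_0:=\beta/(1+\beta)$. For $\vt\in\R$, define
\begin{align*}
x_1&=\int_1^q\frac{1-k(s)}s\,ds-k\cos^2\vt-\tfrac12\sin^2\vt, & u&=q(1-k)\cos\vt,\\
x_2&=(\tfrac12-k)\sin\vt\cos\vt-\tfrac12\vt, & w&=-mqk\sin\vt .
\end{align*}
Differentiation gives $du=qe\cdot dx$ and $dw=mq\,e^\perp\cdot dx$. Since $(q(1-k))'=\Pi(mq)'/(mq)^2>0$,
\[
u_qw_\vt-u_\vt w_q=-(q(1-k))'\,mqk\cos^2\vt-mq(1-k)^2\sin^2\vt<0 .
\]
Thus $(q,\vt)\mapsto x$ is a local diffeomorphism. For each $q\ge1$, the map $\vt\mapsto x_2$ is a decreasing bijection of $\R$. It follows that $x_1$ is strictly monotone in $q$ for fixed $x_2$, and it is increasing, as one sees at $\vt=0$. So $\{q>1\}$ is mapped diffeomorphically onto a region lying to the right of, and adjacent to, the cycloid
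\[
x=\big(-\tfrac12\sin^2\vt,\ \tfrac14\sin2\vt-\tfrac12\vt\big).
\]
In this region, $Du=qe$ and $Dw=m(Du)^\perp$, so \eqref{MFG} holds.

The cycloid has a cusp at the origin. Near the origin and to the left of the cycloid, set $m=w=0$. There, define $u(x)$ as the value of $u$ at the nearest point of the arch lying on the same side of the $x_1$-axis as $x$. Each arch bounds, together with its chord, a convex set, and $u=\cos\vt$ is an arc length parameter on it. Hence $|Du|\le1$ in the empty region, and $u$ is continuous across the axis by symmetry. As $w$ vanishes on the cycloid, $Dw=m(Du)^\perp$ holds across it, and we have a weak solution.

To leading order at the origin,
\[
x_1=(1-k_0)(q-1)-\tfrac12\vt^2,\qquad x_2=-k_0(q-1)\vt-\tfrac13\vt^3 .
\]
On the line $x_1=0$, therefore, $P\asymp|x_2|^{2/3}$ and $|\vt|\asymp|x_2|^{1/3}$. On the free boundary, $|x_2|\asymp|x_1|^{3/2}$.
\end{proof}

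On a small disc about the origin, this pair solves the entry-exit problem of \cite{AAG}. One takes as exit the set where $mDu\cdot\nu<0$, with exit cost $u$, and prescribes the inflow $mDu\cdot\nu$ on the rest of the circle.

\subsection{A collapsing empty ball}

The next construction is analogous to the collapsing cavities of gas dynamics \cite{Hu} and the focusing solutions of the porous medium equation \cite{ArG}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(b)]
\textbf{Step 1 (reduction).} For radial solutions with velocity $v=-u_r$, system \eqref{TD} gives
\[
v_t+vv_r=P_r,\qquad P_t+vP_r+\beta P\big(v_r+(N-1)v/r\big)=0 .
\]
Let $0<\ep<1$, $\lambda=1-\ep$, and $s=tr^{-\lambda}$. We seek $v=-r^\ep\phi(s)$ and $P=Z(s)v^2$ with $\phi,Z>0$. Put $X=\lambda s\phi$ and $y=1+X$, and let a prime denote $\phi^{-1}(y^2+\beta X^2Z)\,d/ds$. Solving the two equations for the derivatives, we obtain
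\begin{equation}\label{ode}
\begin{aligned}
X'&=y(y-\ep)+ZX(\beta NX-2\ep),\\
Z'&=Z\big[\beta\ep+\beta(N-1)y+Z(4\ep-2\beta(N-1)X)\big],
\end{aligned}
\end{equation}
together with
\begin{equation}\label{odephi}
\phi'/\phi=XZ\big(2\ep+\beta(N-\lambda)\big)-\ep y(2Z-1).
\end{equation}

\textbf{Step 2 (shooting).} The point $(X,Z)=(-1,0)$ is a saddle of \eqref{ode}. Consider its unstable orbit in $Z>0$. It starts with slope $Z/y=\ep(1+\beta)/(\beta N+2\ep)$, remains in $X>-1$, and depends continuously on $\ep$. Let $X_*=2\ep/(\beta N)$. While $X\le X_*$, we have $Z'\ge\beta\ep Z+4\ep Z^2/N$. So either the orbit \emph{overshoots}, that is, crosses $X=X_*$ (necessarily transversally), or $Z\to\infty$.

In the variables $(X,1/Z)$, after dividing the vector field by $Z$, the line $1/Z=0$ is invariant and has two equilibria. The point $X=0$ is a sink. The point $X=X_*$ is a saddle, on whose stable orbit
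\begin{equation}\label{stable}
(X_*-X)Z\to\frac{(1+X_*)(X_*+\lambda)}{2\ep(1+2/N)} .
\end{equation}
An orbit that does not overshoot tends to one of these points. Overshooting and convergence to the sink are open conditions on $\ep$.

For small $\ep$, the orbit overshoots. To see this, take $\ep=0$ and the orbit through $(-1,1)$. On $-1\le X<0$, it has $X'>0$, $Z\ge1$, and
\[
\frac{d\log Z}{dX}\le C+\min\Big\{\frac{2(N-1)}{N|X|},\ C|X|Z\Big\}.
\]
The first bound gives $|X|Z\le C|X|^{2/N-1}$, and then the second shows that $Z$ is bounded. So this orbit is a graph over $[-1,X_1]$ for some $X_1>0$. The same is true for small $\ep$, and the unstable orbit, which is trapped below this graph, must overshoot.

Consequently, if the orbit does not overshoot for $\ep=\ep_1$, then it connects the two saddles for some $\ep\in(0,\ep_1]$.

\textbf{Step 3 ($N=2$).} We show that for $\ep=1/3$ the orbit tends to the sink. Put $\omega=1-3\beta X$ and $\Xi=2\omega Z/y$. Initially, $\Xi=1+\beta$. While $X<X_*$,
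\[
3y'=y(3y-1-X\Xi),\qquad 3\omega\,\Xi'=\Xi\big[\Xi(2y+X\omega)+\beta\omega(1+3y)-(1+3\beta)(3y-1)\big].
\]
Let $z=y/(1+X_*)\in(0,1)$ and $\bar\Xi=1+\beta+(1+2\beta)z$. Where $\Xi=\bar\Xi$, expansion gives $3\omega(\Xi-\bar\Xi)'=\beta yQ$, with
\[
Q=\beta^{-1}z^2(4-2z)-z(5-22z+14z^2)+\beta(1-z)(3-2z+32z^2)+12\beta^2z(1-z)(1+2z).
\]
Only the second term can be negative, and only for $z<1/3$. There it exceeds $-5z$, while the first and third terms add up to at least $2z(\frac{10}3\cdot\frac23\cdot2.9)^{1/2}>5z$. Hence $Q>0$.

Along the orbit, we can thus write $3(\Xi-\bar\Xi)'=k(\Xi-\bar\Xi)+\beta yQ/\omega$, where $k\to-(1+\beta)$ at the initial saddle. Variation of constants gives $\Xi>\bar\Xi$. This excludes overshooting, which would give $\Xi\to0$. It also excludes \eqref{stable}, which would give $\Xi\to\frac32+3\beta$, whereas $\bar\Xi\to2+3\beta$. So there is a connection with $\ep<1/3$.

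\textbf{Step 4 (large $N$).} We show that the orbit does not overshoot for $\ep=e^{-N/(10a)}$. Write $\xi=-X$, and for $\xi_1:=\ep N^{-3/4}\le\xi<1$, let
\[
Y(\xi)=\frac14-\frac aN\Big(\log\frac1\xi+\frac\ep\xi\Big),\qquad \bar Z=\frac{Yy^2}{\xi^2},\qquad \kappa=2-\frac{\xi Y_\xi}Y .
\]
For large $N$, we have $1/8\le Y\le1/4$ and $\kappa>0$. The orbit starts above the curve $Z=\bar Z$. On that curve, with $J=1+Y(\beta N+2\ep/\xi)$,
\[
X'\le y^2J,\qquad (\log\bar Z)'\le yJ\Big(2+\frac{\kappa y}\xi\Big),\qquad (\log Z)'\ge\beta(N-1)\,y\Big(1+\frac{2Yy}\xi\Big).
\]
For large $N$, we have $2J<\beta(N-1)$. Also, $\kappa J\le2J-\beta N\xi Y_\xi\le2\beta(N-1)Y$. Hence the orbit stays above the curve, and if it reaches $\xi=\xi_1$, then $Z\ge N^{3/2}/(9\ep^2)$. Since $Z$ increases, the orbit cannot then cross $X=X_*/2$, where $X'\le4-Z\ep^2/(\beta N)<0$.

\textbf{Step 5 (the solution).} Given a connection, define $\phi$ by \eqref{odephi} and set $s=X/(\lambda\phi)$. Then $s'=(y^2+\beta X^2Z)/\phi>0$. At the initial saddle, the right side of \eqref{odephi} decays exponentially, so $\phi$ has a positive limit and $s$ tends to some $s_0<0$. At the final saddle, $d\log\phi/d\log Z=-\lambda/2+O(1/Z)$, so $1/\phi\asymp s\asymp Z^{\lambda/2}\to\infty$.

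Thus $v$ and $P$ are defined for $r>0$, $s>s_0$, and they satisfy $v^2+P\le C(r+|t|^{1/\lambda})^{2\ep}$. By homogeneity and the equation for $v$, the function
\[
u=-\frac{rv+\lambda t(P-v^2/2)}{1+\ep}
\]
satisfies $u_r=-v$ and $-u_t+\frac12u_r^2=P$.

What remains is the hole $\{t<0,\ r<R(t)\}$, where $R(t)=(t/s_0)^{1/\lambda}$. On its boundary, $P=0$ and $v=dR/dt$. Since $R$ is strictly convex and superlinear, each point $(t,r)$ of the hole lies on the tangent to the graph of $R$ at exactly one earlier time $t'$. At that point, set $m=0$ and define $u$ by its first-order Taylor polynomial at $(t',R(t'))$. The extension is the envelope of these affine functions. It is therefore locally Lipschitz and satisfies $-u_t+\frac12u_r^2=0$.

The flux vanishes on the boundary of the hole and is locally bounded near the axis, so the transport equation holds in distributions. Finally, $P(0,x)=Z(0)\phi(0)^2|x|^{2\ep}$. We take $\alpha=2\ep$, using Step 4 for large $N$, and Step 3 with dummy variables otherwise.
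\end{proof}

\section{The Equations along Streamlines}\label{sec:stream}

This section and the next prove the following local estimate.

\begin{proposition}\label{prop:local}
If $\bar x\in O$ and $V(\bar x)\le-\ep_0<0$, then \eqref{main} holds at $\bar x$, with a uniform constant that depends also on $\ep_0$.
\end{proposition}

Fix $\bar x\in\overline O$ with $V(\bar x)\le-\ep_0$. Subtracting a linear function from $u$ and rescaling $p$, we may assume that $H(\bar x,0)\le-\ep_0$ and $|Du|\le1$. By Lemma~\ref{lem:cont}, it suffices to treat the case where $P(\bar x)$ is small. We then work in a small disc about $\bar x$ where $P$ is small and $H(x,0)\le-\ep_0/2$.

\subsection{An equation for the density}

In $O$, write $Du=p=qe(\vt)$. Convexity gives $p\cdot D_pH\ge\ep_0/2$, so the relation $H(x,p)=P$ determines $q$ as a smooth function of $(x,\vt,P)$ up to $P=0$. A \emph{coefficient} is a smooth function of $(x,\vt,\sqrt P)$ determined by the data. We denote coefficients by $l$ and positive coefficients by $k$.

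The flux is continuous, so there is a stream function $w\in C^1$ with $Dw=m(D_pH)^\perp$. Set
\[
b=\frac{D_pH}{p\cdot D_pH},\qquad T=b\cdot D,\qquad N=e^\perp\cdot D,\qquad \varrho=Nw=m\,e\cdot D_pH=k_0P^{1/\beta}.
\]
Up to additive constants, we use $t=u$ and $M=w$ as local coordinates in $O$. Then $\partial_t=T$ and $\partial_M=\varrho^{-1}N$, so $[T,N]=(T\log\varrho)N$. Applying this identity to $x$ gives
\[
-e\,T\vt-b_xe^\perp-b_\vt N\vt-b_PNP=(T\log\varrho)\,e^\perp .
\]
From $H=P$ and $b\cdot p=1$, we obtain $b\cdot p_\vt=0$, $b_\vt\cdot p=0$, and $b_P\cdot p=-1/(p\cdot D_pH)<0$. Moreover, $q\,b_\vt\cdot e^\perp=b_\vt\cdot p_\vt=D^2_pHp_\vt\cdot p_\vt/(p\cdot D_pH)>0$. The two components of the identity are therefore
\begin{equation}\label{first}
T\vt=k_1NP+l_1,\qquad -T\log\varrho=k_2N\vt+l_2NP+l_3 .
\end{equation}
Define
\[
c=(\beta k_1k_2P\varrho^2)^{1/(2a)},\qquad f=\log c,\qquad S=c^a\partial_M=(\beta k_1k_2P)^{1/2}N,\qquad \nabla=(T,S).
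\]
Since $c=k\sqrt P$, coefficients are smooth functions of $(x,\vt,c)$. We set $c=0$ outside $O$. The unknown $c$ is chosen so that the leading operator below does not depend on $H$:
\[
\cL f:=f_{tt}+(1-a)f_t^2+e^{2af}\big(f_{MM}+(1+a)f_M^2\big)=T^2f+S^2f+(1-a)(Tf)^2+(Sf)^2 .
\]

\begin{lemma}\label{lem:structure}
In $O$, every coefficient satisfies $|\nabla l|\le C(1+c|\nabla f|)$, and
\begin{equation}\label{ineq}
|\cL f|\le C\mathcal R,\qquad \mathcal R:=1+|\nabla f|+c|\nabla f|^2+c|\nabla\nabla f| .
\end{equation}
Moreover, there is a smooth function $\Theta(x,\vt)$, with $\Theta-\vt$ periodic in $\vt$, such that for all $\zeta\in C^1$,
\begin{equation}\label{jac}
d\Theta\wedge df\ge\big(C^{-1}|\nabla f|^2-C\big)\,dx,\qquad |d\Theta\wedge d\zeta|\le C(1+|\nabla f|)|\nabla\zeta|\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Call a quantity \emph{minor} if it has the form $l+c\,l'Tf+c\,l''Sf$. The components of $\nabla x$ and $\nabla c$ are minor. Insert $\log P=2f+l$ and $\log\varrho=2f/\beta+l'$ into \eqref{first}. This expresses $T\vt$ and $S\vt$ as minor quantities plus terms $c\,l\,T\vt$ and $c\,l\,S\vt$. Since $c$ is small, we can solve this linear system, and $\nabla\vt$ is minor. By the chain rule, $\nabla l$ is minor for every coefficient $l$. Consequently, $|\nabla E|\le C\mathcal R$ for every minor $E$.

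Now \eqref{first} reads
\begin{equation}\label{CR}
T\vt=l_1+\kappa(Sf+E_1),\qquad S\vt=-\kappa(Tf+E_2),\qquad \kappa=2\Big(\frac{k_1P}{\beta k_2}\Big)^{1/2}=kc,
\end{equation}
with $E_1,E_2$ minor. Substitute \eqref{CR} into $TS\vt-ST\vt=a\,Tf\,S\vt$ and divide by $\kappa$. Since $\nabla\log\kappa-\nabla f$ is minor and $|Sl_1|\le Cc(1+|\nabla f|)$, we obtain \eqref{ineq}.

Let $\Theta$ solve
\[
b(x,\vt,0)\cdot D_x\Theta+l_1(x,\vt,0)\,\Theta_\vt=0,\qquad \Theta=\vt\ \text{ on }\{(x-\bar x)\cdot e(\vt)=0\}.
\]
This Cauchy problem is noncharacteristic for $x$ near $\bar x$, because $b\cdot e>0$. As $\Theta(\bar x,\vt)=\vt$, we have $\Theta_\vt\asymp1$ there. By \eqref{CR},
\[
(T\Theta,S\Theta)=\kappa\Theta_\vt\,(Sf,-Tf)+O(c+c^2|\nabla f|).
\]
Finally, $d\Theta\wedge d\zeta=c^{-a}(T\Theta\,S\zeta-S\Theta\,T\zeta)\,dt\wedge dM$, and $dt\wedge dM=m\,p\cdot D_pH\,dx\asymp c^{a-1}dx$. This proves \eqref{jac}.
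\end{proof}

We use \eqref{ineq} in the following form.

\begin{lemma}\label{lem:touch}
Let $z$ be a point with $c(z)>0$, let $0<\sigma\le1$, and put $\partial'=(\sigma\partial_t,\sigma c(z)^a\partial_M)$. Suppose that $F\in C^2$ touches $f$ at $z$, and that $|\partial'F|+|\partial'^2F|\le C_1$ there. If $F\ge f$ near $z$, then $\sigma^2\cL F\ge-C(c+\sigma)$ at $z$. If $F\le f$ near $z$, then $\sigma^2\cL F\le C(c+\sigma)$ at $z$. Here $C$ depends on $C_1$.
\end{lemma}

\begin{proof}
In the first case, $X=\partial'^2(F-f)\ge0$ at $z$. By \eqref{ineq}, $\sigma^2\cL F-\operatorname{tr}X\ge-C(c+\sigma)-C'c\operatorname{tr}X$, with $C'$ independent of $C_1$. Since $c$ is small, $C'c\le1$. The second case is symmetric.
\end{proof}

\subsection{Streamlines}

Let $\lambda_0>0$ be a small parameter. By Lemma~\ref{lem:cont}, there is a uniform $r\le\lambda_0^2$ such that, if $P(\bar x)\le r$, then
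\[
c\le\lambda_0\quad\text{in }\cB:=B_{r/\lambda_0}(\bar x).
\]
We assume this from now on. The constants above do not depend on $\lambda_0$. The remaining lemmas of Sections~\ref{sec:stream} and~\ref{sec:growth} hold once $\lambda_0$ is small enough.

A \emph{streamline} is a maximal integral curve of $T$ in $O\cap\frac12\cB$. It is \emph{complete} if both of its ends lie in $O\cap\partial(\frac12\cB)$.

\begin{lemma}\label{lem:complete}
For almost every $s$, all streamlines in $\{w=s\}$ are complete.
\end{lemma}

\begin{proof}
The form $d\Theta$ is closed in $O$. Hence $\int d\Theta\wedge d\big(\zeta^2(c^{a-1}-\delta)_+\big)=0$ for $\zeta\in C_c^\infty(\cB)$ and $\delta>0$. Using \eqref{jac} and Young's inequality, and letting $\delta\to0$, we find $\int_O\zeta^2c^{a-1}|\nabla f|^2dx<\infty$. Since $|Dw|\asymp c^{a-1}$, the coarea formula shows that, for almost every $s$, $Tf$ is square integrable along every streamline in $\{w=s\}$. Streamlines have finite duration, because $Tu=1$. So $f$ is bounded along each of them, and none can end on $\partial O$.
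\end{proof}

Next we use the optimality of streamlines. Fix $x_1\in\cB$, and let $\ell$ be the support function of $\{p:H(x_1,p)\le P(x_1)\}$. The set $\{\ell\le1\}$ is smooth and uniformly convex. Consider the points $x$ with $|x-x_1|+|P(x)-P(x_1)|\le\omega$. At such points, the body $\{H(x,\cdot)\le P(x)\}$ lies between the $(1\pm C\omega)$-dilates of the body at $x_1$. Since $P$ is continuous and $H(x,Du)\le P$ almost everywhere, we have
\begin{equation}\label{calib}
\ell(b)\le1+C\omega,\qquad u(y')-u(y)\le(1+C\omega)\,\ell(y'-y).
\end{equation}
The first bound holds at such points of $O$, and the second holds if the segment $[y,y']$ consists of such points.

Suppose that an arc $\bx$ of a streamline and its chord consist of such points. Let $h$ be its duration and $\bar v$ its mean velocity. Then $\ell(\bar v)\ge1-C\omega$. Choose $p$ in the body at $x_1$ with $p\cdot\bar v=\ell(\bar v)$, and let $v_p$ maximize $p\cdot v$ over $\{\ell\le1+C\omega\}$. Uniform convexity gives $|\dot\bx-v_p|^2\le C(1+C\omega-p\cdot\dot\bx)$. Averaging, we obtain
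\begin{equation}\label{straight}
\frac1h\int|\dot\bx-\bar v|^2\,dt\le C\omega .
\end{equation}

\subsection{Coordinates across the empty set}

Fix a base point $x_0\in\overline O\cap B_r(\bar x)$, and set $\Phi=(t,M)=(u-u(x_0),w-w(x_0))$. Let $I$ be the interior of the interval $M(B_r(x_0))$. Define
\[
R=(-2r,2r)\times I,\qquad K=2+3\sup|b|,\qquad U=O\cap B_{Kr}(x_0)\cap\Phi^{-1}(R).
\]
Since $Dw\ne0$ in $O$, the set $U$ contains $O\cap B_r(x_0)$.

\begin{lemma}\label{lem:chart}
The map $\Phi$ is injective on $U$. The function $c\circ\Phi^{-1}$, extended by zero outside $\Phi(U)$, is continuous on $R$. The angle $\vt$ has a single-valued smooth branch on $U$.
\end{lemma}

\begin{proof}
\textbf{Step 1 (streamlines are almost parallel).} Here $o(1)$ refers to $\lambda_0\to0$. Let $\bx_1,\bx_2$ be complete streamlines, parametrized so that $\bx_i(0)\in B_{Kr}(x_0)$, and put $h=\lambda_0^{-1/4}r$. Apply \eqref{straight} with $\omega=C\lambda_0$. On $[-h,h]$, the curve $\bx_i$ stays within $o(1)r$ of a uniform motion whose velocity $v_i$ satisfies $\ell(v_i)=1+o(1)$. Since $u(\bx_2(h))-u(\bx_1(-h))\ge2h-2Kr$, \eqref{calib} gives $\ell(v_1+v_2)\ge2-o(1)$. Hence $v_1-v_2=o(1)$.

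Consider the strip of half-width $2Kr$ centered at $x_0$ whose sides are perpendicular to $v_1$. Every complete streamline that meets $B_{Kr}(x_0)$ has an arc that crosses this strip in the direction of $v_1$. This arc contains all points of the streamline in the ball, since their parameters differ by at most $2Kr$. The arcs are disjoint, so the parts of the strip lying to their left are nested.

\textbf{Step 2 (injectivity).} Let $y_1,y_2\in B_{Kr}(x_0)$ lie on different complete streamlines. By Sard's theorem in one variable and Lemma~\ref{lem:complete}, for almost every $s$, the segment $[y_1,y_2]$ meets $\{w=s\}$ in finitely many transversal crossings of complete streamlines. The difference $w(y_2)-w(y_1)$ is the integral in $s$ of the signed number of these crossings. An arc contributes $\pm1$ if it separates $y_1$ from $y_2$, and $0$ otherwise. By nestedness, only one sign occurs. The streamlines that pass close to $y_1$, on the side of $y_2$, do separate the two points. Hence $w(y_1)\ne w(y_2)$.

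Suppose now that two points of $U$ have the same image. As $\Phi$ is a local diffeomorphism on $O$, we may perturb them so that both lie on complete streamlines. They then lie on the same streamline, along which $u$ is injective. This is a contradiction.

\textbf{Step 3 (continuity).} For almost every $s\in I$, a complete streamline with $M=s$ meets $B_r(x_0)$. Its part with $|t|<2r$ lies in $B_{(K-1)r}(x_0)$ and is mapped onto $(-2r,2r)\times\{s\}$. By injectivity and density, $U\subset\overline{B_{(K-1)r}(x_0)}$. Thus, if $y_j\in U$, $c(y_j)\ge\delta>0$, and $\Phi(y_j)\to z\in R$, then every limit point of $(y_j)$ is in $U$, and $z\in\Phi(U)$. This proves continuity.

\textbf{Step 4 (the angle).} Let $\mathcal C\subset U$ be a positively oriented smooth Jordan curve. Then $\Phi(\mathcal C)$ is a smooth Jordan curve. Its signed area is the integral of $m\,Du\cdot D_pH$ over the interior of $\mathcal C$, which is positive. So the tangents of both curves turn once in the positive direction. It follows that the loop $D\Phi|_{\mathcal C}$ is contractible in $GL^+(2)$, and its first row $Du$ has winding number zero. Such curves generate the first homology of $U$.
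\end{proof}

We write $c$ also for the extended function on the $(t,M)$-plane. The next lemma says that its zero set in $R$ consists of horizontal slits, each of which reaches a side of $R$.

\begin{lemma}\label{lem:slit}
Each horizontal line meets $\{c>0\}$ in a possibly empty interval.
\end{lemma}

\begin{proof}
Otherwise, there is a thin closed rectangle $Q\subset R$ that contains a zero of $c$ and has $c>0$ on $\partial Q$. Here we use that $c>0$ on almost every horizontal section of $R$. By continuity, $A(s):=|Q\cap\{c\le e^{-s}\}|$ is positive for all $s$.

For large $s$ and $0<h\le1$, the function $\varphi=\min\{h,(-f-s)_+\}$ is Lipschitz on $Q$ and vanishes on $\partial Q$. The form $d\varphi$ is compactly supported in $\{c>0\}$, where $\Theta$ is single-valued. Hence $\int_Qd\Theta\wedge d\varphi=0$. On the support of $d\varphi$, we have $c\asymp e^{-s}$. Thus \eqref{jac} gives
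\[
\int_Q\big(\varphi_t^2+e^{-2as}\varphi_M^2\big)\,dt\,dM\le CA(s).
\]
The inequalities $\int\varphi^2\le Cr^2\int\varphi_t^2$ and $\int\varphi^2\le\int|\varphi_t|\int|\varphi_M|$ then yield
\[
A(s+1)\le Cr^2A(s),\qquad h^2A(s+h)\le Ce^{as}A(s)^2 .
\]
As $r$ is small, the first bound gives $e^{as}A(s)\to0$. Iterating the second with $h=2^{-j}$, $j\ge1$, gives $A(s+1)=0$ for large $s$. This is a contradiction.
\end{proof}

\section{The Growth Estimate}\label{sec:growth}

In this section, the base point $x_0$ lies in $O\cap B_r(\bar x)$, so that $0\in I$.

\subsection{Propagation of low density}

\begin{lemma}\label{lem:low}
Let $c(x_0)\le\delta$ and $0<\tau\le r$. There is a continuum $\Gamma$ in the $(t,M)$-plane on which
\[
|M|\le C\delta^a\tau,\qquad c^a\,(\tau+|t|)\le8\delta^a\tau,
\]
and which either {\rm(i)} meets both lines $t=\pm\tau$, or {\rm(ii)} meets the line $t=0$ and one of the lines $t=\pm r$.
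\end{lemma}

\begin{proof}
Let $\kappa_0>0$ be small, depending only on $a$, and put $\Delta=4\delta^a\tau/\kappa_0$. If $[-\Delta,\Delta]\not\subset I$, a horizontal segment outside $R$ satisfies (i). Otherwise, $Q=[-\tau,r]\times[-\Delta,\Delta]$ is contained in $R$. On $Q$, define $c_\kappa\ge0$ by
\[
c_\kappa^a=\frac{\kappa(\Delta^2-M^2)}{\Delta\sigma},\qquad \sigma=2\tau+t,\qquad 0<\kappa\le\kappa_0 .
\]
The function $F=\log c_\kappa$ satisfies
\[
F_{tt}+(1-a)F_t^2=\frac1{a^2\sigma^2},\qquad e^{2aF}\big(|F_{MM}|+F_M^2\big)\le\frac{C\kappa^2}{\sigma^2}.
\]
Hence $\sigma^2\cL F\ge1/(2a^2)$. By Lemma~\ref{lem:touch}, $F$ cannot touch $f$ from below in the interior of $Q$.

At the origin, $c_{\kappa_0}^a=2\delta^a>c^a$. Let $\Gamma_+$ be the component of $Q\cap\{c\le c_{\kappa_0}\}$ that contains the origin. We claim that it meets $t=-\tau$ or $t=r$. If it contains a zero of $c$, this follows from Lemma~\ref{lem:slit}. If it contains no zero and meets neither line, it lies in the interior of $Q$. Then $c/c_{\kappa_0}$ has a minimum on $\Gamma_+$ with value in $(0,1)$, attained at an interior point of $\Gamma_+$. There, some $c_\kappa$ touches $c$ from below, which is impossible.

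The stated bounds hold on $\Gamma_+$. Reversing $t$ gives a second continuum $\Gamma_-$ through the origin, which meets $t=\tau$ or $t=-r$. We take $\Gamma=\Gamma_+\cup\Gamma_-$.
\end{proof}

\subsection{The cusp barrier}

For $\tau\le r$ and $\lambda\le\lambda_0$, let
\[
W(\tau,\lambda)=\{x\in O\cap B_\tau(x_0):|M|<\lambda^a\tau\}.
\]
Working \emph{in units $(\tau,\lambda)$} means measuring $t$, $M$, and $c$ in multiples of $\tau$, $\lambda^a\tau$, and $\lambda$. This preserves the form of $\cL$ and $\nabla$. The equation $\cL\log c=0$ has the exact solution given implicitly by $t=c^2/n-n^2M^2/(4c^{2n})$, which vanishes on the negative $t$-axis. Our barrier is a perturbation of it.

\begin{lemma}\label{lem:barrier}
Work in units $(\tau,\lambda)$, and suppose that $c\le1$ on $W(\tau,\lambda)$. Let $t_0\in\{0,1\}$ and $\delta>0$. Let $\Gamma$ be a continuum that meets the lines $t=-1$ and $t=t_0$, and on which
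\[
|M|\le\delta^{n+1},\qquad c\le\delta,\qquad c^{2n}|t-t_0|\le\delta^{2n+2}.
\]
Then, at every point of $W(\tau/2,\lambda)$,
\begin{equation}\label{alt}
c\le C\delta\qquad\text{or}\qquad C^{-1}c^2\le t-t_0+CM^2c^{-2n}.
\end{equation}
The same statement holds with $t$ replaced by $-t$.
\end{lemma}

\begin{proof}
We will choose $K_0$ large and then $\Lambda_0$ large. Until the final paragraph, $C$ depends on neither.

\textbf{Step 1 (construction).} Let $\mu=2\delta^{n+1}$ and $\epsilon=\frac14\min\{1,1/\beta\}$. For $\Lambda\ge\Lambda_0$, set
\[
c_0=(K_0\Lambda\mu)^{1/(n+1)},\qquad \omega=(c/c_0)^{1/\beta},\qquad h(c)=\frac1\Lambda\exp\Big(\epsilon c+\frac{\epsilon\omega}{1+\omega}\Big),
\]
\[
A(c)=\frac2n\int_0^cs\,h(s)\,ds,\qquad B(c)=\frac{n^2}{4c^{2n}h(c)} .
\]
For $c\le1$, we have $A\asymp cA'\asymp c^2/\Lambda$ and $B\asymp\Lambda c^{-2n}$. The derivatives of $A$ and $B$ with respect to $(\log c,\log\Lambda)$ are $O(A)$ and $O(B)$. The function $\eta=ch'/h=\epsilon c+\epsilon\omega/(\beta(1+\omega)^2)$ satisfies
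\begin{equation}\label{eta}
\eta\le\frac1{2\beta},\qquad c\eta'\ge-\frac\eta\beta,\qquad \eta\ge C^{-1}(c+\iota),
\end{equation}
where $\iota$ is the indicator function of $\{c_0\le c\le2c_0\}$.

Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
\Psi_\pm(t,M,c,\Lambda)=t-t_0+\delta^2-A+B\,\big(M\pm\mu\chi(c/c_0)\big)^2 .
\]
For large $\Lambda_0$, we have $c_0\ge\delta$, and $A(c)<\delta^2$ whenever $c\le\min\{1,2c_0\}$. This has two consequences at points of $W(\tau,\lambda)$.
\begin{itemize}
\item On $\Gamma$, both $\Psi_\pm$ are positive, since $B(M\pm\mu)^2\ge C^{-1}\Lambda|t-t_0|$ there.
\item If $t\ge t_0$ and one of $\Psi_\pm$ is nonpositive, then $c>2c_0$, so $\Psi_+=\Psi_-$ nearby.
\end{itemize}
In the strip $-1<t<t_0$, the continuum $\Gamma$ separates $\{M<-\mu/2\}$ from $\{M>\mu/2\}$. Let $\Psi=\Psi_-$ on the component of the strip minus $\Gamma$ that contains the first set, and let $\Psi=\Psi_+$ elsewhere. By the two consequences above, the set $\{\Psi\le0\}$ is closed, and $\Psi$ is smooth near it.

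\textbf{Step 2 (a touching point).} Let $0\le\zeta\le1$ be the product of a smooth cutoff in $(x-x_0)/\tau$ and one in $M$. We choose it equal to $1$ on $W(\tau/2,\lambda)$ and supported in $\{|x-x_0|\le3\tau/4,\ |M|\le3/4\}$. The components of $\nabla x$ are coefficients, so in the present units Lemma~\ref{lem:structure} gives
\begin{equation}\label{cut}
|\nabla\zeta|\le C,\qquad|\nabla\nabla\zeta|\le C(1+|\nabla f|).
\end{equation}
Let $\mathcal Z$ be the set of pairs $(x,\Lambda_1)\in W(\tau,\lambda)\times[\Lambda_0,\infty)$ such that $\zeta(x)>0$ and $\Psi\le0$ at $x$ with $\Lambda=\Lambda_1\zeta(x)^{-2}$. We claim that $\mathcal Z$ is empty.

At a point of $\mathcal Z$ with $c\le c_0$, we have $t<t_0$, and the choice of sign gives $|M\pm\mu|\ge\mu/2$. Hence $\Lambda\mu^2\le Cc^{2n}$. At a point with $c>c_0$, we have $\Lambda\mu\le c^{n+1}$. In both cases, $\Lambda$ is bounded above and $c$ is bounded below. So $\mathcal Z$ is compact. If it is not empty, take the largest $\Lambda_1$ that occurs. For this value, $\Psi\ge0$ on $W(\tau,\lambda)\cap\{\zeta>0\}$, with equality at some point $z$.

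\textbf{Step 3 (scales at $z$).} At $z$, write $Y=M\pm\mu\chi$, and put
\[
\sigma=\frac{c^2}\Lambda+\frac{|Y|}{c^a},\qquad \mathcal N=\frac{\Lambda\sigma^2}{c^2}\asymp A+BY^2 .
\]
Then $\sigma\le\mathcal N$. Since $\Psi=0$, we have $BY^2\le C$, and hence
\begin{equation}\label{sigma}
\sigma\le Cc\Lambda^{-1/2}\le Cc\,\zeta\Lambda_0^{-1/2}.
\end{equation}
If $\iota=1$, then $\mu\le\sigma c^a/K_0$. If $\iota=0$, then $\chi$ is locally constant.

Let $\partial'$ be as in Lemma~\ref{lem:touch}. By these bounds, all first and second derivatives of $\Psi$ with respect to $\partial'$, $\log c$, and $\log\Lambda$ are $O(\mathcal N)$. The terms in which $\chi$ is differentiated are $O(\iota\mathcal N/K_0)$. In particular, $-c\,\partial_c\Psi\asymp\mathcal N$. Thus, regarding $\zeta$ as a function of $(t,M)$, the equation $\Psi(t,M,e^F,\Lambda_1\zeta^{-2})=0$ defines a smooth function $F$ that touches $f$ from above at $z$.

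By \eqref{cut} and \eqref{sigma}, $|\partial'\log\zeta|\le Cc\Lambda_0^{-1/2}$. Therefore $\sigma|\nabla f|=|\partial'F|\le C$ at $z$, and \eqref{cut} then gives $|\partial'^2\log\zeta|\le Cc\Lambda_0^{-1/2}$. So $|\partial'^2F|\le C$. Lemma~\ref{lem:touch}, converted to the present units, yields
\begin{equation}\label{lower}
\sigma^2\cL F\ge-C(\lambda c+\tau\sigma)\ge-C\lambda_0c .
\end{equation}
Define $F_0$ in the same way as $F$, but with $\Lambda$ and $\chi$ frozen at their values at $z$. Implicit differentiation and the preceding bounds give
\begin{equation}\label{freeze}
\sigma^2|\cL F-\cL F_0|\le C\big(c\Lambda_0^{-1/2}+\iota/K_0\big)\quad\text{at }z.
\end{equation}

\textbf{Step 4 (the frozen barrier).} If $c$ is defined implicitly by $t=\cT(c,M)$, then
\[
-c\,\cT_c^3\,\cL\log c=\cT_{cc}+\frac ac\cT_c+c^{2a}\Big[\cT_{MM}\cT_c^2-2\cT_{cM}\cT_M\cT_c+\Big(\cT_{cc}-\frac ac\cT_c\Big)\cT_M^2\Big].
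\]
Take $\cT=\text{const}+A-BY^2$. Using $cA''=(1+\eta)A'$, $cB'=-(2n+\eta)B$, and $2c^{2a+1}A'B=n$, we obtain
\[
-(cA'-cB'Y^2)^3\cL F_0=\eta\,cA'+\big((n-2)\eta-\eta^2+c\eta'\big)BY^2+\big(4n\eta+2\eta^2+4c\eta'\big)c^{2a}B^3Y^4 .
\]
Recall that $n-2=2/\beta$ and $c^{2a}B\asymp\Lambda/c^2$. By \eqref{eta}, the right side is at least $C^{-1}\eta\,\mathcal N^2\Lambda/c^2$. Since $cA'-cB'Y^2\asymp\mathcal N$, it follows that
\[
\sigma^2\cL F_0\le-C^{-1}(c+\iota).
\]
This contradicts \eqref{lower} and \eqref{freeze} when $K_0$ and $\Lambda_0$ are large and $\lambda_0$ is small.

Hence $\mathcal Z$ is empty, and $\Psi>0$ on $W(\tau/2,\lambda)$ with $\Lambda=\Lambda_0$. If $c\ge C\delta$ for a large constant $C$, then $\chi=0$ and $A\ge2\delta^2$. This gives \eqref{alt}.
\end{proof}

\subsection{Iteration}

From now on, $\lambda_0$ and $r$ are fixed, and constants may depend on them.

\begin{proposition}\label{prop:growth}
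For all $x_0,y\in O\cap B_r(\bar x)$,
\[
c(y)\le C\big(c(x_0)+|y-x_0|^{1/2}+|w(y)-w(x_0)|^{1/(n+1)}\big).
\]
\end{proposition}

\begin{proof}
For small $\theta,\ep>0$, put $\lambda_j=\theta^j\lambda_0$, $\tau_j=\ep^{n+1}\lambda_j^2$, and $W_j=W(\tau_j,\lambda_j)$. We require $\tau_0\le r/2$, and we claim that
\begin{equation}\label{step}
c\le\lambda_j\text{ on }W_j\quad\text{and}\quad c(x_0)\le\ep\lambda_j\qquad\Longrightarrow\qquad c\le\lambda_{j+1}\text{ on }W_{j+1}.
\end{equation}
Apply Lemma~\ref{lem:low} with $\delta=\ep\lambda_j$ and $\tau=\tau_j$.

In case (i), use units $(\tau_j,\lambda_j)$. On $\Gamma$, we have $|M|\le C\ep^a$ and $c^a(1+|t|)\le8\ep^a$. So Lemma~\ref{lem:barrier} applies with $t_0=1$ and with $C\ep^{a/(n+1)}$ in place of $\delta$. On $W_{j+1}$, we have $t\le1/2$ and $|M|\le\theta^{n+1}$. Hence \eqref{alt} gives, in the original units,
\[
c\le C\big(\ep^{a/(n+1)}+\theta^{1+1/n}\big)\lambda_j\quad\text{on }W_{j+1}.
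\]

In case (ii), note that $\tau_j\le\delta^2$. On $\Gamma$, therefore, $|M|\le C\delta^{n+1}$, $c\le C\delta$, and $c^{2n}|t|\le C\delta^{2n+2}$. Lemma~\ref{lem:barrier}, in the fixed units $(r,\lambda_0)$ and with $t_0=0$, gives $c\le C(\delta+|t|^{1/2}+|M|^{1/(n+1)})$ on $W(r/2,\lambda_0)$. On $W_j$, we have $|t|\le\delta^2$ and $|M|\le\delta^{n+1}$. Hence $c\le C\ep\lambda_j$ there.

The constants do not depend on $\theta$ or $\ep$. Choosing first $\theta$ and then $\ep$ proves \eqref{step}.

Let $\rho$ denote the sum in parentheses in the statement, and fix a large $C_1=C_1(\ep)$. If $\lambda_j\ge C_1\rho$, then $y\in W_j$ and $c(x_0)\le\ep\lambda_j$, so $c(y)\le\lambda_j$ by induction. Taking the largest such $j$ gives $c(y)\le C_1\rho/\theta$. If there is no such $j$, then $c(y)\le\lambda_0\le C_1\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Take $x_0=\bar x$ and let $\bar c=c(\bar x)$. Apply Proposition~\ref{prop:growth} to the pairs $(\bar x,y)$ and $(y,\bar x)$. For a small uniform $\ep$, this gives $c(y)\asymp\bar c$ whenever $y\in O$, $|y-\bar x|\le\ep\bar c^2$, and $|M(y)|\le\ep\bar c^{n+1}$. At such points, $|\partial_tx|\le C$ and $|\partial_Mx|\le C\bar c^{1-a}$. By continuation, $\Phi^{-1}$ is defined on a box $|t|\le\ep'\bar c^2$, $|M|\le\ep'\bar c^{n+1}$, and $c\asymp\bar c$ on this box.

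Rescale the box to unit size. By \eqref{ineq}, the bounded smooth function $v=f-\log\bar c$ satisfies
\[
\Big|\sum a_{ij}v_{ij}\Big|\le C(1+|Dv|^2)
\]
with a measurable, uniformly elliptic matrix $(a_{ij})$. In two variables, this implies $|Dv(0)|\le C$. Indeed, $v$ has an interior H\"older bound \cite{Tr}. On an interior disc, maximize $|Dv|$ times the distance to the boundary. If the maximum is large, dilate about the maximum point so that $|Dv|=1$ there and $|Dv|\le2$ on the unit disc. The planar $C^{1,\alpha}$ estimate \cite[Theorem 12.4]{GT} then bounds the oscillation on this disc from below, which contradicts the H\"older bound.

Hence $|\nabla f|\le Cc^{-2}$ at $\bar x$. By Lemma~\ref{lem:structure}, $|\nabla P|\le C$; that is, $|TP|+P^{1/2}|NP|\le C$. By \eqref{CR}, $|D\vt|\le C/P$. Since $Du$ is a smooth function of $(x,\vt,P)$, \eqref{main} follows.
\end{proof}

\section{Proofs of the Regularity Theorems}\label{sec:proofs}

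\subsection{The estimate for arbitrary potentials}

Where $P$ and $V$ are both small, the equation is close to a $q$-Laplace equation with $q=2+2/\beta$. Iwaniec and Manfredi \cite{IM} proved that planar $q$-harmonic functions belong to $C^{k,\alpha}_{\rm loc}$, where
\begin{equation}\label{IM}
k+\alpha=\frac16\Big(7+\frac1{q-1}+\sqrt{1+\frac{14}{q-1}+\frac1{(q-1)^2}}\Big)>\frac43 .
\end{equation}
We use only this qualitative statement. For related uses of compactness to obtain uniform estimates, see \cite{STU}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $E=P+|V|$, and let $p_*(x)$ be the minimum point of $H(x,\cdot)$. Since $H(x,Du)\le P$, we have $P\ge V$ and $|Du-p_*|^2\le CE$ almost everywhere near $K$.

Let $x_0\in O\cap K$. Suppose that $E\le\kappa^2$ in $B_\rho(x_0)$, where $\kappa$ is small and $\rho\le\kappa^3$. Set
\[
\tilde u(y)=\frac{u(x_0+\rho y)-u(x_0)-\rho\,p_*(x_0)\cdot y}{\rho\kappa},\qquad \tilde H(y,p)=\frac{H(x_0+\rho y,\ p_*(x_0)+\kappa p)}{\kappa^2},
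\]
and $\tilde\gamma(z)=\gamma(\kappa^2z)$. This gives a weak solution in $B_1$ with $|D\tilde u|\le C$, $\tilde P=P/\kappa^2$, and $\tilde V=V/\kappa^2$. In $C^\infty_{\rm loc}$,
\[
\tilde H=\tilde V(0)+\tfrac12D_p^2H(x_0,p_*(x_0))\,p\cdot p+O(\kappa).
\]
So the rescaled data lie in a compact set of admissible pairs, and uniform constants are the same for all of them.

\emph{Claim.} There is $\ep>0$ such that, if also $\kappa\le\ep$ and $E(x_0)\le\ep\kappa^2$, then $E\le(\theta\kappa)^2$ in $B_{\theta^3\rho}(x_0)$ for some $\theta\in[\ep,1/2]$.

Suppose not, and take counterexamples with $\ep\to0$. By Lemma~\ref{lem:cont}, along a subsequence and locally uniformly, $\tilde u\to v$, $\tilde P\to P_\infty$, $\tilde V\to0$, and $\tilde H\to\frac12Ap\cdot p$ with $A>0$. Also, $P_\infty(0)=0$. The convergence of $\tilde u$ is smooth on $\{P_\infty>0\}$, and $D\tilde u\to0$ almost everywhere on the complement. Hence $D\tilde u\to Dv$ almost everywhere, and
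\[
P_\infty=\tfrac12ADv\cdot Dv,\qquad \Div\big(P_\infty^{1/\beta}ADv\big)=0 .
\]
After a linear change of variables, $v$ is $q$-harmonic. By \eqref{IM}, $P_\infty(y)=o(|y|^{2/3})$. So $P_\infty\le\theta^2/2$ in $B_{\theta^3}$ for some $\theta\le1/2$. This contradicts the choice of the sequence and proves the claim.

By Lemma~\ref{lem:cont}, there is a uniform $\rho_0\le\ep^3$ such that $E\le E(x_0)+\ep^2/2$ in $B_{\rho_0}(x_0)$. If $E(x_0)\le\ep^2/2$, we apply the claim repeatedly, starting from $(\kappa,\rho)=(\ep,\rho_0)$. The ratio $\kappa^3/\rho$ stays fixed. Since $E(x_0)>0$, the process stops at a pair with $\tilde E(0)>\ep$. If $E(x_0)>\ep^2/2$, we do not rescale.

In both cases, we have a solution with $P+|V|\ge\ep^2/2$ at the point under consideration. As $P\ge V$, either $P\ge\ep^2/4$ or $V\le-\ep^2/4$ there. So \eqref{main} holds for this solution, by Lemma~\ref{lem:cont} or by Proposition~\ref{prop:local}. Scaling back multiplies each term of \eqref{main} by the fixed number $\kappa^3/\rho$.

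Finally, $P^{3/2}$ is continuous, vanishes outside $O$, and has a gradient that is bounded on $O\cap K$ for every compact $K$. It is therefore locally Lipschitz.
\end{proof}

\subsection{The free boundary}

\begin{proof}[Proof of Theorem~\ref{thm:fb}]
We use Section~\ref{sec:stream} with $\bar x=x_0$. Consider an arc of a streamline of duration $h$. Let $\rho$ be its largest distance from the uniform motion along its chord. By Theorem~\ref{thm:main}, $P$ varies by at most $Ch$ on the arc, and by at most $C(h+\rho^{2/3})$ on the arc and the chord together. So \eqref{straight} holds with $\omega=C(h+\rho^{2/3})$, and $\rho\le Ch\omega^{1/2}$. It follows that $\rho\le Ch^{3/2}$ and $\omega\le Ch$. By \eqref{straight} and Campanato's criterion, streamlines are uniformly $C^{1,1/2}$.

Combining this with Step 1 of Lemma~\ref{lem:chart}, and decreasing $r$ if necessary, we see that the complete streamlines near $x_0$ are disjoint $C^{1,1/2}$ graphs over a common interval. A nonnegative $C^{1,1/2}$ function $\varphi$ satisfies $|\varphi'|\le C\varphi^{1/3}$ away from the ends of its interval. Apply this to the difference of two graphs. Since complete streamlines are dense in $O$, the direction $b/|b|$ is $C^{1/3}$ on $O$ near $x_0$. So is $Du$, which is a smooth function of $(x,b/|b|,P)$.

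Now take complete streamlines through points $y_j\to x_0$. A subsequence converges in $C^1$ to a $C^{1,1/2}$ curve $\bx$ in $\overline O$ with $\bx(0)=x_0$, $\dot\bx=b(\bx)$, and $\Phi(\bx(t))=(t,0)$. Restrict it so that it lies in $B_r(x_0)$. Suppose that $\bx(t_1),\bx(t_2)\in O$ with $t_1<0<t_2$. By Lemma~\ref{lem:slit}, $c>0$ at the origin of the $(t,M)$-plane. By Lemma~\ref{lem:chart}, $c(y_j)$ then has a positive limit, which contradicts $P(x_0)=0$. So one half of the curve lies in $\partial O$.
\end{proof}

\appendix
\section{Continuity of the Pressure}\label{app}

We prove Lemma~\ref{lem:cont} by adapting the half-plane truncations of Santambrogio and Vespri \cite{SV} to a degeneracy set that depends on $x$.

\textbf{Step 1 (approximation).} Fix a disc $B\Subset\Omega$. Choose $L>\sup_B|Du|$ so that $H\ge1$ for $x\in B$ and $|p|\ge L$. Let $\chi(p)$ be a cutoff equal to $1$ for $|p|\le L+2$. Let $\psi(p)$ be smooth and convex, with bounded Hessian, such that $\psi=0$ for $|p|\le L$ and $D^2\psi\ge I$ for $|p|\ge L+1$. Let $G_\ep$ be a mollification of $G$, with $G_0=G$, and set
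\[
F_\ep(x,p)=\chi(p)G_\ep(H(x,p))+C_0\psi(p)+\ep|p|^2 .
\]
For large $C_0$, this function is convex in $p$. On $\{H\ge\delta\}$, and for small $\ep$, we have $D_p^2F_\ep\asymp I$ and $|D^2_{xp}F_\ep|\le C$, with constants depending on $\delta$ but not on $\ep$.

Let $u_\ep$ minimize $\int_BF_\ep(x,Dv)$ with boundary values $u$. These functions are smooth in $B$ and bounded in $H^1$. Minimality and the equation for $u$ give
\[
\int_BF_0(x,Du_\ep)-F_0(x,Du)-D_pF_0(x,Du)\cdot(Du_\ep-Du)\,dx\to0 .
\]
The integrand is nonnegative, so it tends to zero almost everywhere along a subsequence. Therefore $Du_\ep\to Du$ almost everywhere on $\{P>0\}$, and $H(x,Du_\ep)_+\to P$ almost everywhere.

\textbf{Step 2 (half-planes).} Suppose that $H(x,p)\ge\delta$ whenever $p\cdot e\ge k$ and $x$ lies in a disc $B'\subset B$. The function $v=\partial_eu_\ep$ solves $\Div(ADv+h)=0$, where $A$ is uniformly elliptic and $h$ is bounded on $\{v\ge k\}$. By the Caccioppoli and De Giorgi estimates, $\bar v=\max\{v,k\}$ is locally bounded in $H^1\cap L^\infty$ in $B'$, independently of $\ep$. In particular, $Du_\ep$ is locally bounded.

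Let $B_\rho\Subset B'$ and $k\le l'<l\le\min_{\partial B_\rho}v$. Test the equation in $B_\rho$ with $\min\{(l-v)_+,l-l'\}$ and use Sobolev's inequality. This gives
\[
(l-l')^2\,|B_\rho\cap\{v<l'\}|\le C\,|B_\rho\cap\{v<l\}|^2 .
\]
Stampacchia's iteration yields $\bar v\ge\min_{\partial B_\rho}\bar v-C\rho$ in $B_\rho$. The upper bound is obtained in the same way, so
\[
\osc_{B_\rho}\bar v\le\osc_{\partial B_\rho}\bar v+C\rho .
\]
By the $H^1$ bound, some circle with radius between $\rho$ and $\sqrt\rho$ has oscillation at most $C|\log\rho|^{-1/2}$. Hence the functions $\bar v$ are locally equicontinuous in $B'$.

\textbf{Step 3 (conclusion).} Fix $x_0\in B$ and $\delta>0$, and let $\mathcal E=\{p:H(x_0,p)\le2\delta\}$. On a small disc about $x_0$, Step 2 applies to every closed half-plane disjoint from the convex set $\mathcal E$. The corresponding functions $\max\{p\cdot e,k\}$ separate any two points that are not both in $\mathcal E$. By the Stone--Weierstrass theorem, $\varphi(Du_\ep)$ is equicontinuous at $x_0$ for every continuous $\varphi$ that vanishes on $\mathcal E$.

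Take $\varphi(p)=(H(x_0,p)-2\delta)_+$ and its products with the components of $p$. Since $\delta$ is arbitrary, Step 1 shows that $P$ and $P\,Du$ have continuous representatives. For a given accuracy, only finitely many half-planes are used, and the same ones serve for nearby points and nearby data. So the moduli of continuity are uniform. Near a point where $P\ge\delta$, the equation is therefore smooth and uniformly elliptic on a disc of uniform radius, and Schauder theory gives the remaining assertions. \qed

\end{document}
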